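# The refined flop formula for arbitrary Calabi–Yau flops

Claude

*Autonomous unpublished manuscript*

**Abstract.** Toda showed that Donaldson–Thomas series of two-dimensional sheaves on a Calabi–Yau threefold change by theta functions when one irreducible curve is flopped. We prove a Hodge-theoretic refinement, valid for every flop. One specialization contains Toda's theorem. Another gives its Euler characteristic version, previously known only in length one. The main step is to prove that refined BPS invariants of flopping curves are independent of the Euler characteristic, as conjectured by Davison.

## 1. Results

Let $X$ and $X^\dagger$ be smooth projective complex threefolds with $K=0$ and $H^1(\mathcal O)=0$. Let $f:X\to Y$ and $f^\dagger:X^\dagger\to Y$ be birational morphisms onto a normal projective variety, contracting no divisor. We assume nothing about the exceptional curves or the relative Picard number.

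Fix ample divisors $\omega$ on $Y$, $H$ on $X$ and $H^\dagger$ on $X^\dagger$. Identify the groups $H^2(-,\mathbb Q)$ of $X$ and $X^\dagger$ by strict transform, and the groups $H_2=H^4$ dually. For a divisor class $P$, put
$$\mathsf Z_X(P)=\sum_{\beta,n}\mathrm{DT}(0,P,-\beta,-n)\,q^nt^\beta .$$
Here $\mathrm{DT}(v)$ is the refined invariant (§2) counting $f^*\omega$-slope semistable two-dimensional sheaves with Mukai vector $v$. It is a function of Hodge variables $u_1,u_2$. The series specializes to Toda's Behrend-weighted series $\mathsf Z^B_X$ and to his unweighted series $\mathsf Z^\chi_X$.

### Previous results

Toda [T, Theorem 1.1] expressed $\mathsf Z^B_{X^\dagger}/\mathsf Z^B_X$ by theta functions when the exceptional locus is one irreducible curve. He did the same for $\mathsf Z^\chi$ when the curve has length one [T, Theorem 3.21]. For other contractions of relative Picard number one, he gave a product formula in unevaluated invariants of one-dimensional sheaves [T, Theorem 3.10]. I know of no later improvement.

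Toda's main computation deforms the curve to $(-1,-1)$-curves. This fails for unweighted and refined invariants, which are not deformation invariant. What is needed instead is the $\chi$-independence predicted by Davison's strong rationality conjecture [Da]. It was known in length one [DM1] and for a family of length two flops [vG1], and [vG2] gives partial symmetries in general. It was recently proved for a different class of threefolds, $S\times\mathbb A^1$ with $S$ a symplectic surface [DHKSV].

### New results

Let $\beta$ be an effective class contracted by $f$. Let $M_\beta$ be Katz's moduli scheme [Ka] of stable sheaves of class $\beta$ with $\chi=1$. It is finite, and empty for almost all $\beta$ (Lemma 1). Its length $n_\beta$ is the genus zero Gopakumar–Vafa invariant.

At each point $x$, the scheme $M_\beta$ is the critical scheme of an isolated hypersurface singularity $W_x$. Let $\Omega_\beta(u_1,u_2)$ be the Hodge polynomial of the sum of their vanishing cohomologies, normalized to be self-dual. It is a sum of $n_\beta$ monomials $w=u_1^au_2^b$ with $a,b\in\mathbb Q$, and it is invariant under $w\mapsto w^{-1}$.

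Put $y=(u_1u_2)^{1/2}$. For $m\in\mathbb Z$ and $\epsilon=\pm1$, define
$$\frac{y^m-y^{-m}}{y-y^{-1}}\,\Omega_\beta=\sum_w c_{\beta,m}(w)\,w,$$
$$\vartheta_\epsilon(z)=q^{1/12}z^{-1/2}\prod_{n\ge0}(1-\epsilon q^nz)\prod_{n\ge1}(1-\epsilon q^nz^{-1}),\qquad
\Theta_{\beta,m}=\prod_w\vartheta_{(-1)^m}(wt^\beta)^{c_{\beta,m}(w)}.$$
In Toda's notation, $\vartheta_{1}=i\vartheta_{1,1}/\eta$ and $\vartheta_{-1}=\vartheta_{1,0}/\eta$. Call $\beta$ *flopped* if $H^\dagger\cdot\beta<0$.

**Theorem A.** *Choose any orientation data on $X$ and transport it to $X^\dagger$ along a chain of flop equivalences. Then*
$$\mathsf Z_{X^\dagger}(P)=\mathsf Z_X(P)\prod_{\beta\ \mathrm{flopped}}\Theta_{\beta,P\cdot\beta}.$$

The product is finite, so it is a meromorphic Jacobi form of weight zero. Factors with negative exponents may be moved to the left side.

Take each $W_x$ in an odd number of variables, adding a square if necessary, and let $\mathsf T_x$ be its monodromy. Put $\Delta_\beta(z)=\prod_{x\in M_\beta}\det(1-z\mathsf T_x)$. All roots of this polynomial are roots of unity.

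**Corollary B.** *With products over the flopped classes,*
$$\mathsf Z^B_{X^\dagger}(P)=\mathsf Z^B_X(P)\prod_\beta\vartheta_{(-1)^{P\cdot\beta}}(t^\beta)^{n_\beta P\cdot\beta},$$
$$\mathsf Z^\chi_{X^\dagger}(P)=\mathsf Z^\chi_X(P)\prod_\beta\Big(q^{n_\beta/12}t^{-n_\beta\beta/2}\prod_{n\ge0}\Delta_\beta(q^nt^\beta)\prod_{n\ge1}\Delta_\beta(q^nt^{-\beta})\Big)^{P\cdot\beta}.$$

For one irreducible curve, the first formula is Toda's main theorem. Its extension to reducible curves should also be accessible by deformation, unlike the second formula and Theorem A.

For a curve $C$ of length one and width $k$, we get $\Delta_C=1+z+\dots+z^k$, which is Toda's polynomial. Laufer's length two flop has contraction algebra $\mathbb C\langle a,b\rangle/(ab+ba,a^2-b^3)$. There $W_x$ has type $D_5$ in class $C$, so $\Delta_C=(1+z)(1+z^4)$, while $\Delta_{2C}=1+z$.

Let $\mathfrak M_{\beta,n}$ be the stack of $H$-semistable sheaves of contracted class $\beta$ with $\chi=n$. In the notation of §2, the refined BPS invariants $\Omega_{\beta,n}$ are defined, one slope $\lambda$ at a time, by
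$$1+\sum_{n=\lambda H\cdot\beta}[\mathfrak M_{\beta,n}]\,x^{(\beta,n)}=\operatorname{Exp}\Big(\sum_{n=\lambda H\cdot\beta}\frac{\Omega_{\beta,n}}{y^{-1}-y}\,x^{(\beta,n)}\Big).\tag{1}$$

**Theorem C.** *For every contracted class $\beta$ and every $n\in\mathbb Z$, we have $\Omega_{\beta,n}=\Omega_\beta$.*

We prove this by showing that a Hecke operator of the kind proposed in [Da] is an isomorphism of BPS cohomology for $n\gg0$. Its commutator with a lowering operator is computed in the spirit of Nakajima's and Neguț's calculations on surfaces. The new ingredient is a double point formula with supports (Lemma 3).

All results here assume that $X$ is projective Calabi–Yau. Toda's length one formula for $\mathsf Z^\chi$ holds without the Calabi–Yau condition.

## 2. Refined invariants

A monodromic mixed Hodge structure has Hodge numbers $h^{a,b}$ with $a,b\in\mathbb Q$, where $e^{2\pi ia}$ is the eigenvalue of monodromy [KS]. Put
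$$\operatorname{Hdg}=\sum(-1)^ih^{a,b}(H^i)\,u_1^au_2^b.$$
This is a $\lambda$-ring homomorphism, with monomials as line elements, and $\operatorname{Hdg}(\mathbb L^{1/2})=-y$. We write $\operatorname{Exp}$ for the plethystic exponential.

We use the following known facts.

* $D^b(X)$ has orientation data compatible with direct sums [JU]. Any such data gives a monodromic mixed Hodge module $\varphi$ on the stack of sheaves, equal on critical charts to the normalized vanishing cycles [BBBBJ, De].
* The shifted symplectic form is induced by the Calabi–Yau structure of $D^b(X)$ [BD], which is unique up to a scalar. So Fourier–Mukai equivalences transport orientation data and $\varphi$.
* For a stack $\mathcal S$ of finite type over the stack of sheaves, put $[\mathcal S]=\operatorname{Hdg}H_c(\mathcal S,\varphi)$. If $\mathcal S_i$ has Mukai vector $v_i$, the stack of short exact sequences with subobject in $\mathcal S_1$ and quotient in $\mathcal S_2$ has class $(-y)^{\chi(v_1,v_2)}[\mathcal S_1][\mathcal S_2]$ [De, Theorem 1.2].

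Thus $\mathcal S\mapsto\mathsf A(\mathcal S)=\sum_v[\mathcal S_v]x^v$ is a homomorphism from the Hall algebra to the quantum torus with product $x^vx^{v'}=(-y)^{\chi(v,v')}x^{v+v'}$.

Let $\mathcal C_\mu$ consist of zero and the semistable pure two-dimensional sheaves with slope $(\mathrm{ch}_2\cdot f^*\omega)/(\mathrm{ch}_1\cdot f^*\omega^2)=\mu$. Define
$$\sum_v\mathrm{DT}(v)x^v=(y^{-1}-y)\log\mathsf A(\mathcal C_\mu).$$
Lemma 6 supplies the necessary boundedness.

By Joyce's no-poles theorem [J1], $(\mathbb L-1)$ times the Hall algebra logarithm is a combination of varieties, with coefficients regular at $\mathbb L=1$. We may therefore make two substitutions.

* The substitution $u_1^au_2^b\mapsto1$ turns the stalks of $\varphi$ into the Behrend function. It gives $\mathsf Z^B$.
* The substitution $u_1^au_2^b\mapsto e^{2\pi ia}$ takes Lefschetz numbers of monodromy, and sends $\mathbb L^{1/2}$ to $1$. By A'Campo [A], the monodromy of the Milnor fibre at any critical point has Lefschetz number zero. So every stalk of $\varphi$ is sent to $1$, and we get $\mathsf Z^\chi$.

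Put $G_{\beta,m}(z)=\prod_w(1-(-1)^mwz)^{c_{\beta,m}(w)}$. The symmetry of $\Omega_\beta$ gives
$$G_{\beta,-m}=G_{\beta,m}^{-1},\qquad G_{\beta,m}(z)=z^{mn_\beta}G_{\beta,m}(z^{-1}),\tag{2}$$
$$\Theta_{\beta,m}=q^{mn_\beta/12}t^{-mn_\beta\beta/2}\prod_{n\ge0}G_{\beta,m}(q^nt^\beta)\prod_{n\ge1}G_{\beta,m}(q^nt^{-\beta}).\tag{3}$$
The first substitution sends $G_{\beta,m}(z)$ to $(1-(-1)^mz)^{mn_\beta}$. The second sends $y$ to $-1$ and the monomials of $\Omega_\beta$ to the eigenvalues of the $-\mathsf T_x$, so it sends $G_{\beta,m}$ to $\Delta_\beta^m$. Hence Theorem A implies Corollary B.

## 3. Sheaves on the exceptional curves

The series (1) is a product over the singular points of $Y$. In §§3–4 we therefore fix one such point $p$. Let $C=\bigcup C_i$ be its reduced fibre, and let $\beta$ denote a cycle on $C$.

**Lemma 1** (compare [vG2]). *The stable one-dimensional sheaves on $C$ have finitely many cycle classes. There are finitely many of each slope.*

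*Proof.* Work near $p$, and let $Y_0$ be a general hyperplane section through $p$. By [R], $Y_0$ is du Val, $X_0=f^{-1}(Y_0)$ is normal, and the minimal resolution of $Y_0$ factors through a map $\nu:\tilde X_0\to X_0$.

A stable sheaf $F$ is killed by $\mathfrak m_p$, so it lives on $X_0$. From $R\nu_*L\nu^*F=F$ we get an exact sequence
$$0\to R^1\nu_*L_1\nu^*F\to F\to\nu_*\nu^*F\to0.$$
The first term has finite length, so it vanishes by purity. Hence $\operatorname{Hom}(\nu^*F,\nu^*F')=\operatorname{Hom}(F,F')$ for stable $F,F'$.

Let $\alpha_F\neq0$ be the cycle of $\nu^*F$. Riemann–Roch and Serre duality on $\tilde X_0$ give
$$-\alpha_F\cdot\alpha_{F'}\le\hom(F,F')+\hom(F',F).$$
So $\alpha_F$ is a root of a finite root system, and distinct stable sheaves of the same slope have distinct roots. ∎

**Lemma 2.** *The class $[\mathfrak M_{\beta,n}]$ depends only on the underlying classical stack, and not on its d-critical structure or orientation.*

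*Proof.* By Lemma 1 and Luna's slice theorem, each connected component is $[Z/G]$, where $G$ is a product of general linear groups and $Z$ is affine with a single closed orbit, a fixed point $0$. An equivariant double cover of $Z$ has two fixed points and an Artinian ring of invariants, so it is trivial. Hence all orientations are isomorphic.

Embed $Z$ equivariantly in $T_0Z$. Two d-critical structures are represented by invariant polynomials $W_0,W_1$, each with critical scheme $Z$ in a neighbourhood of $Z$ [J2]. By Nakayama's lemma and equivariance, the same holds for $W_s=W_0+s(W_1-W_0)$, for $s$ in a Zariski open set $B\ni0,1$.

We now use the standard Kuo–Teissier argument. Near a point $(z,s)\in Z\times B$, the Bochnak–Łojasiewicz inequality gives
$$|W_1-W_0|(x)\le c\,|x-z|\,|d(W_1-W_0)|\le c'|x-z|\,|d_xW_s|.$$
The vector field $\partial_s-(W_1-W_0)\overline{\nabla W_s}/|\nabla W_s|^2$ preserves the nonzero levels of $W(x,s)=W_s(x)$. By the inequality, its flow changes $|x-z|$ by bounded factors. So it identifies the cohomology of the Milnor fibres at $z$ as $s$ varies.

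Thus $\phi_W\mathbb Q$ is locally constant along each $\{z\}\times B$, and it restricts to $\phi_{W_s}\mathbb Q$ on each slice. The groups $H_c^i(Z,\phi_{W_s}\mathbb Q)$ therefore form variations of monodromic mixed Hodge structure on the connected curve $B$. Their Hodge numbers are constant, and they determine the class of $[Z/G]$. ∎

Tensoring with $\mathcal O(H)$ now shows that $\Omega_{\beta,n}$ is periodic in $n$. Also $\Omega_{\beta,1}=\Omega_\beta$, since $(\beta,1)$ is not a sum of two classes of the same slope.

### The quiver model

The objects of ${}^0\mathrm{Per}(X/Y)$ supported on $C$ are the finite length modules over a complete 3-Calabi–Yau algebra [V1]. The simple objects are $S_0=\omega_{f^{-1}(p)}[1]$ and $S_i=\mathcal O_{C_i}(-1)$. Their Ext-quiver $Q$ is symmetric.

This algebra is quasi-isomorphic to the completed Ginzburg algebra of $(Q,W)$, where $W$ comes from a cyclic minimal model of the Ext algebra [V2]. Since $X$ is projective Calabi–Yau, $W$ can be chosen convergent ([T2, §6]; see also [HK]). Its trace, also written $W$, is a holomorphic function near $0$ on each affine quotient $N_d=\operatorname{Rep}_d(Q)/\!/G_d$. Formally along the nilpotent representations, its critical stack is the moduli stack of perverse coherent sheaves. We always work over small neighbourhoods of $0\in N_d$.

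Put $\phi=(R\Gamma_{\{\operatorname{Re}W\ge0\}}\mathbb Q)|_{W=0}$. For a smooth stack $\mathfrak Y$ over $N_d$, let $\mathbb H(\mathfrak Y)$ be the stalk cohomology at $0$ of the direct image of $\phi$. It has pullbacks, proper pushforwards and Thom–Sebastiani isomorphisms, all compatible with monodromic Hodge structures. In bounded degrees it is computed on the usual finite-dimensional approximations of $\mathfrak Y$. See [Da, §2] for this analytic setting.

Identify dimension vectors $d$ with classes $(\beta,n)$. Then $\chi(d)=n$ is the dimension at vertex $0$. Put $\deg d=H\cdot\beta$, so that $\deg S_i>0$ for $i\ne0$. Give representations the slope $-\deg/(\chi+\varepsilon\deg)$, with $\varepsilon>0$ small.

For $\deg d>0$ and $n>0$, the semistable nilpotent critical points are exactly the $H$-semistable sheaves. Indeed, $\mathcal H^{-1}[1]$ or a maximal destabilizing subsheaf would destabilize the module. Conversely, a perverse subobject of a semistable sheaf is an extension of a subsheaf by a sheaf with negative slopes.

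These points have finite image in the coarse semistable space $N_d^{ss}$, by Lemma 1. They are open in the critical locus, because deformations of these sheaves stay on $C$. Since $N_d^{ss}\to N_d$ is proper, there are no other semistable critical points near $0$.

The integrality theorem [DM2, Theorem A], followed by vanishing cycles as in [Da], gives for each slope
$$\bigoplus_d\mathbb H(\mathfrak R_d^{ss})\otimes\mathbb L^{-\dim\mathfrak R_d/2}\cong\operatorname{Sym}\Big(\bigoplus_{d\neq0}V_d\otimes\mathbb L^{1/2}\otimes H^*(B\mathbb G_m)\Big).\tag{4}$$
Here $\mathfrak R_d$ is the stack of representations of $Q$. The BPS cohomology $V_d$ is the cohomology of $\phi_W\mathrm{IC}_{N^{ss}_d}$, or zero if there is no stable representation.

This perverse sheaf is self-dual with finite support, so $V_d$ is self-dual and lies in degree zero, as in [Da]. Dualizing (4) and using Lemma 2 gives
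$$\Omega_{\beta,n}=\operatorname{Hdg}V_{\beta,n}\qquad(n>0).\tag{5}$$

## 4. Proof of Theorem C

Fix $\beta$, take $n\gg0$, and write $V_n=V_{\beta,n}$.

### Hecke operators

Let $\delta$ be the class of a point. Let $\mathsf M$ be the smooth variety of representations of dimension $\delta$ generated at vertex $0$. Equivalently, all their nonzero proper subrepresentations have positive degree. Put $\kappa=\dim\mathsf M$, and normalize the universal representation by $\mathcal T_0=\mathcal O$.

The nilpotent critical points of $\mathsf M$ are the sheaves $\mathcal O_x$ with $x\in C$, because a nonzero subobject $\mathcal H^{-1}[1]$ has negative degree. So the critical scheme is a smooth threefold germ $X'\supset C$, formally isomorphic to $X$ along $C$, and $W$ is Morse–Bott. As $C$ is simply connected, there is a Thom class $\tau$ of degree $\kappa-3$ with
$$\mathbb H(\mathsf M)=H^*(C)\,\tau,\qquad \mathbb H_C(\mathsf M)=(H_2(C)\oplus H_0(C))\,\tau .$$
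The subscript $C$ denotes supports over $C\subset\mathsf M$.

For an integer $a\ge0$, let $\mathfrak U^a_n\subset\mathfrak R_{\beta,n}$ be the open substack defined by two conditions:

* every nonzero subrepresentation has $\deg>0$;
* every nonzero quotient has $\chi>a\deg$.

This is a union of Harder–Narasimhan strata. Its critical points are nilpotent, since their Harder–Narasimhan factors are.

The direct images to $N_d$ of the constant sheaves on the strata are pure, so the stratification splits, as in [DM2, Theorem B]. By (4) and the symmetry of $Q$, a stratum with $j$ factors contributes to $\mathbb H(\mathfrak U^a_n)$ only in degrees at least $\dim\mathfrak U^a_n+j$. Restriction to the semistable locus therefore gives
$$\mathbb H^{\dim\mathfrak U_n^a+1}(\mathfrak U^a_n)\cong V_n,\tag{6}$$
up to the normalizing Tate twist.

For $a\ge1$, the following are direct consequences of the definitions.

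1. If $F'\in\mathfrak U^a_{n+1}$ and $F'/F$ has dimension $\delta$, then $F'/F\in\mathsf M$ and $F\in\mathfrak U_n^{a-1}$.
2. If $F\in\mathfrak U^a_n$ and $T\in\mathsf M$, then $\operatorname{Hom}(T,F)=0$. An extension of $T$ by $F$ lies in $\mathfrak U^a_{n+1}$ exactly when it is nonsplit.
3. For such $F$ and $T$, every nonzero map $F\to T$ is onto. Two such maps with different kernels give a surjection onto $T_1\oplus T_2$. (In either case, the image would otherwise have $\deg>0$ and $\chi\le1$.)

The smooth stack $\mathfrak Z^a_n$ of inclusions $F\subset F'$ as in property 1 has maps
$$\mathfrak U_n^{a-1}\times\mathsf M\xleftarrow{\ \pi\ }\mathfrak Z_n^a\xrightarrow{\ \iota\ }\mathfrak U^a_{n+1}.$$
The map $\pi$ is smooth. Over $\mathfrak U^a_n\times\mathsf M$ it is the projective bundle of $\mathcal N=\operatorname{Ext}^1_Q(\mathcal T,F)$, with $F'/F=\mathcal T(-1)$. Let $r_n$ be the rank of $\mathcal N$. The map $\iota$ is projective, and by the symmetry of $Q$ its relative dimension is $-r_n$. The Euler form of $Q$ gives
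$$r_n-r_{n-1}=\kappa-1\geq 2.\tag{7}$$

Put $h=-c_1((F'/F)_0)$ and define
$$\mathsf E=\iota_*\pi^*:\mathbb H(\mathfrak U^{a-1}_n\times\mathsf M)\to\mathbb H(\mathfrak U^a_{n+1}),$$
$$\mathsf F=\pi_*(h\cup\iota^*(-)):\mathbb H(\mathfrak U^a_{n+1})\to\mathbb H_C(\mathfrak U^a_n\times\mathsf M).$$
The operator $\mathsf F$ has supports over $C$ because every quotient of a critical $F'$ is nilpotent.

Let $\mathsf e_n(b)=\mathsf E(b\boxtimes c_1(H)\tau)$. Let $\mathsf f_n(b)$ be $(-1)^{r_n}$ times the coefficient of $[\mathrm{pt}]\tau$ in $\mathsf F(b)$. Since $\dim\mathfrak U_{n+1}-\dim\mathfrak U_n=2r_n+\kappa-1$, these maps preserve the degrees singled out in (6). We obtain
$$\mathsf e_n:V_n\to V_{n+1},\qquad \mathsf f_n:V_{n+1}\to V_n.$$
The map $\mathsf e_n$ is a morphism of monodromic mixed Hodge structures, because $c_1(H)\tau$ spans a copy of $\mathbb L^{(\kappa-1)/2}$.

### A double point formula with supports

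Let $\iota:Z\to U$ be a proper map of complex manifolds with $\dim U=\dim Z+r$. Let $W$ be holomorphic on $U$, and suppose that $W$ and $W\iota$ vanish on their critical loci $K_U$ and $K_Z$. Assume:

* (a) The locus $\Sigma$ where $\iota$ is not an immersion has codimension greater than $r$.
* (b) The complement $D^\circ$ of the diagonal $\Delta$ in $Z\times_UZ$ is smooth of dimension $\dim Z-r$.

Let $D$ be the closure of $D^\circ$. Let $S\subset K_Z$ be a closed set containing $\iota^{-1}K_U$, $\Sigma\cap K_Z$ and $p_1(D\cap(K_Z\times K_Z))$.

Let $\xi$ be the gradient of $\operatorname{Re}W$ for a Hermitian metric on $U$. Let $\Xi\subset Z$ be the union of $\Sigma$ and the locus where $\xi$ is tangent to $Z$. Then $\Xi\cap K_Z\subset S$, since $dW(\xi)>0$ off $K_U$. On $Z\setminus\Sigma$, the section $\xi$ localizes the Euler class of the normal bundle. By (a), this class extends uniquely to a class $c\in H^{2r}_\Xi(Z)$.

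**Lemma 3.** *For $b\in H^*(K_Z,\phi)$, the equality*
$$\iota^*\iota_*b=[D]_*b+c\cup b$$
*holds in $H^*_S(K_Z,\phi)$. Each term carries its natural supports.*

*Proof.* Shrink $U$ around $W^{-1}(0)$ so that $b$ is represented by a class supported on $\{\operatorname{Re}W\iota\ge0\}$. Rescale all gradients to make them complete. After applying a gradient flow on $Z$, we may assume that $b$ is supported on a closed set $B\subset\{\operatorname{Re}W\iota>0\}\cup K_Z$.

Let $\sigma_s$ be the flow of $\xi$. Let $\Gamma\subset Z\times Z\times[0,1]$ be the closure of
$$\{(z_1,z_2,s):s>0,\ \iota z_1=\sigma_s\iota z_2\}.$$
Pulling back the Thom class of the diagonal of $U$ gives a Borel–Moore class on the part $0<s<1$. Its boundary is $\gamma_1-\gamma_0$, with $\gamma_i$ on the fibre $\Gamma_i$. The correspondence $\gamma_1$ acts as $\iota^*(\sigma_1\iota)_*$, which represents the left side with its natural supports.

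We have $\Gamma_0\subset D\cup\Delta(\Xi)$, and we claim that $\gamma_0=[D]+\Delta_*c$ on this set. By (a), it suffices to check this away from $\Delta(\Sigma)$, where $D$ and $\Delta$ are disjoint. Along $D^\circ$ it follows from the transversality (b). Along $\Delta$, the tangential part of the equation $\iota z_1=\sigma_s\iota z_2$ determines $z_1$. The normal part is $s(\bar\xi(z_2)+O(s))=0$, where $\bar\xi$ is the normal component of $\xi$. Dividing by $s>0$ does not change the Thom class, and the limit as $s\to0$ is the localized Euler class. This proves the claim.

It remains to check that the homology between $\gamma_0$ and $\gamma_1$ respects supports. Suppose $(z_1,z_2,s)\in\Gamma$ with $z_2\in B$. Then $\operatorname{Re}W(\iota z_1)\ge\operatorname{Re}W(\iota z_2)\ge0$. If $z_1\in K_Z$, both inequalities are equalities, so $z_2\in K_Z$. For $s>0$ this forces $\iota z_1\in K_U$. For $s=0$ the pair lies in $D\cup\Delta(\Xi)$. In both cases $z_1\in S$. ∎

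### The commutator

**Proposition 4.** *For $n\gg0$, we have $\mathsf f_n\mathsf e_n-\mathsf e_{n-1}\mathsf f_{n-1}=(H\cdot\beta)\,\mathrm{id}$ on $V_n$.*

*Proof.* Apply Lemma 3 to finite-dimensional approximations of $\iota:\mathfrak Z^2_n\to\mathfrak U^2_{n+1}$, with $r=r_n$. Since $\pi$ is smooth, $K_Z$ is the locus where both $F$ and $T=F'/F$ are critical. Let $S\subset K_Z$ be the locus where $T\in C$.

*Step 1: the hypotheses.* The kernel of $d\iota$ is $\operatorname{Hom}(F,T)$. By property 3, the pairs $(F,T)$ where it is nonzero form the image of $\mathfrak Z^1_{n-1}$. This image has codimension at least $r_{n-1}+\kappa=r+1$, which gives (a).

Let $\mathfrak Y$ be the stack of diagrams $F_1\supset F''\subset F_2$, with $F_i\in\mathfrak U^1_n$ and both quotients of dimension $\delta$. It is smooth, of dimension
$$\dim\mathfrak U_{n-1}+2(\kappa+r_{n-1}-1)=\dim\mathfrak Z_n^2-r.$$
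A point of $D^\circ$ is a diagram $F_1\subset F'\supset F_2$ with $F_1\ne F_2$. By property 3, taking $F''=F_1\cap F_2$ defines an open immersion $D^\circ\to\mathfrak Y$, whose inverse is the pushout. This gives (b).

On the three sets that $S$ must contain, $T$ is a quotient of a critical representation, namely $F'$, $F$ and $F_2$ respectively. So $T$ is nilpotent, as required.

*Step 2: the double point term.* Restrict to $F_1\in\mathfrak U^2_n$. On $\mathfrak Y$ put $T_1=F_2/F''$, $T_2=F_1/F''$ and $h'=-c_1((F_2/F'')_0)$. The map from $\mathfrak Y$ to the stack of pairs $(F_1,T_1)$ is proper. By base change, pulling back from $(F_2,T_2)$, multiplying by $h'$ and pushing forward gives
$$(\mathsf E\otimes1)\circ(\text{swap of the factors }\mathsf M)\circ(\mathsf F\otimes1),\tag{8}$$
with supports in $T_1\in C$.

By property 2, the complement of $D^\circ$ in $\mathfrak Y$ is the locus where $T_1\cong T_2$ and the two extension classes are proportional. It has codimension $\kappa+r_{n-1}-1=r\ge2$.

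Resolve the closure of $D^\circ$ in the stack of quadruples $F''\subset F_1,F_2\subset F'$. The resolution is proper over the pairs $(F_1,T_1)$, so it maps properly and birationally to both $D$ and $\mathfrak Y$. The class $h=-c_1((F'/F_1)_0)$ pushes forward to $h'$ on $\mathfrak Y$, because the two agree outside codimension two. By the projection formula, the contribution of $D$ to $\mathsf F\mathsf E$ is (8).

The swap introduces the sign $(-1)^{\kappa-3}$, which equals $(-1)^{r_n-r_{n-1}}$ by (7). So $D$ contributes $\mathsf e_{n-1}\mathsf f_{n-1}$ to $\mathsf f_n\mathsf e_n$.

*Step 3: the diagonal term.* Let $K$ be the critical locus in $\mathfrak U^2_n$. The remaining term of $\mathsf F\mathsf E$ is multiplication by
$$\pi_*(h\cup c)\in H^4_{K\times C}(K\times X')=H^0(K)\otimes H_2(C).$$
It suffices to show that this class is $(-1)^r\beta$. Fix $F\in K$ and a small two-dimensional complex ball $\mathbb B\subset X'$, transverse to $C_i$ at a general point. We must show that its integral over $\mathbb B$ is $(-1)^r\beta_i$, where $\beta=\sum\beta_iC_i$.

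Put
$$B_0=\bigoplus_j\operatorname{Hom}(F_j,\mathcal T_j),\qquad B_1=\bigoplus_{j\to k}\operatorname{Hom}(F_j,\mathcal T_k).$$
The Ginzburg resolution computes $R\operatorname{Hom}_X(F,\mathcal O_x)$, formally along $C$, by the complex
$$B_0\longrightarrow B_1\xrightarrow{\operatorname{Hess}W}\mathcal N^\vee.\tag{9}$$
Here the last, surjective, differential has been replaced by its kernel. Thus (9) represents the derived dual of $F$. On $\mathbb B$ it is exact off the centre, and its localized second Chern character is $\beta_i$.

Embed $\mathfrak Z_n^2$ in the Grassmann bundle of graded subspaces of $F'$. This presents the normal complex of $\iota$ as $B_0(-1)\to B_1(-1)$, and $\xi$ lifts to a continuous section $\tilde\xi$ of $B_1(-1)$. By its uniqueness, $c$ is the localized Thom–Porteous class of the locus where
$$B_0(-1)\oplus\mathbb C\tilde\xi\longrightarrow B_1(-1)$$
is not injective.

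On $K_Z$, the form $dW$ is a functional on $B_1(-1)$. Since $W$ is invariant under scaling $T$, this functional is linear in the extension class. It is therefore the composite
$$\ell:B_1(-1)\to\mathcal N^\vee(-1)\to\mathbb C$$
induced by (9). Off the centre of $\mathbb B$ we have $\ell(\tilde\xi)=dW(\xi)>0$.

Now glue a second ball to $\mathbb B$ to obtain $S^4$. Extend $B_0$ and $\mathcal N$ as trivial bundles. Use a splitting of (9) over $\partial\mathbb B$ to extend $B_1$, so that (9) stays exact on the second ball. Then
$$\int_{S^4}c_2(B_1)=\int_{S^4}\operatorname{ch}_2(B_0-B_1+\mathcal N^\vee)=\beta_i.$$
The condition $\ell(\tilde\xi)>0$ is convex, so $\tilde\xi$ extends subject to it. This creates no new degeneracy. By the Thom–Porteous formula, the required integral is
$$\int_{S^4\times\mathbb P^{r-1}}h\,c_r\big((B_1-B_0)(-1)\big)=\int h\,(-h)^{r-2}c_2(B_1)=(-1)^r\beta_i.\qquad∎$$

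### End of the proof

Put $m=H\cdot\beta>0$, and suppose that Proposition 4 holds for $n\ge n_0$. Let $\mu_n(\lambda)$ be the multiplicity of $\lambda+nm$ as an eigenvalue of $\mathsf f_n\mathsf e_n$. The maps $\mathsf f_n\mathsf e_n$ and $\mathsf e_n\mathsf f_n$ have the same nonzero eigenvalues, with multiplicities. Hence $\mu_{n+1}(\lambda)=\mu_n(\lambda)$ unless $\lambda=-nm$.

If $\mathsf e_n$ has a kernel, it follows that $\mu_{n_0}(-nm)=\mu_n(-nm)\ne0$. This can happen for only finitely many $n$. So $\mathsf e_n$ is injective for $n\gg0$.

By (5), $\dim V_n$ is periodic. Therefore $\mathsf e_n$ is an isomorphism of monodromic mixed Hodge structures for $n\gg0$. The periodic sequence $\Omega_{\beta,n}$ is thus eventually constant, hence constant, and equal to $\Omega_{\beta,1}=\Omega_\beta$. ∎

## 5. Proof of Theorem A

By [Ko], $X\dashrightarrow X^\dagger$ is a composite of flops of extremal rays over $Y$, through smooth projective Calabi–Yau threefolds. Consider one step,
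$$X\xrightarrow{\ g\ }Y'\xleftarrow{\ g^+}X^+,$$
and let $f^+:X^+\to Y$ be the induced map. Stability is still defined by $\omega$.

Let $\mathcal F$ consist of the pure one-dimensional sheaves contracted by $g$ whose Harder–Narasimhan slopes are negative. Define $\mathcal F^+$ on $X^+$ in the same way, but allowing slope zero. We use these properties of Bridgeland's equivalence $\Phi:D^b(X)\to D^b(X^+)$ ([Br], [V1], [T, Lemmas 2.5–2.9]).

* It is the identity off the exceptional loci, commutes with derived direct image to $Y'$, and preserves $\mathcal O$.
* It identifies the hearts $\langle\mathcal F[1],{}^\perp\mathcal F\rangle$ and $\langle\mathcal F^+[1],{}^\perp\mathcal F^+\rangle$.
* There are linear maps $\psi_0,\psi_1$ such that
$$\Phi_*(0,P,\beta,n)=(0,P,\beta+\psi_1(P),n+\psi_0(P)).$$
Here $g_*\psi_1=0$ and $24\psi_0(P)=(c_2(X)-c_2(X^+))\cdot P$.

Set $\Omega_{-\beta}=\Omega_\beta$, and set $\Omega_\beta=0$ if neither of $\pm\beta$ is effective.

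**Lemma 5** (compare [vG2]). *The function $\beta\mapsto\Omega_\beta$, on classes contracted over $Y$, is the same for $X$ and $X^+$.*

*Proof.* Let $\mathcal K_f$ be the category of sheaves with $Rf_*=0$. These are the contracted semistable sheaves of slope zero. Define $\mathcal K_g$, $\mathcal K_{f^+}$ and $\mathcal K_{g^+}$ likewise, and put
$$\mathcal Q=\{F\in\mathcal K_f:\operatorname{Hom}(\mathcal K_g,F)=0\},\qquad\mathcal Q^+=\{F\in\mathcal K_{f^+}:\operatorname{Hom}(F,\mathcal K_{g^+})=0\}.$$
Intersect the two hearts with the kernels of direct image to $Y$. The results are $\mathcal K_f$ and $\langle\mathcal K_{g^+}[1],\mathcal Q^+\rangle$. Hence $\Phi(\mathcal K_g)=\mathcal K_{g^+}[1]$, and taking right orthogonals gives $\Phi(\mathcal Q)=\mathcal Q^+$.

The first equality, with Lemma 2 and Theorem C, handles the classes contracted by $g$. The second gives
$$\mathsf A(\mathcal K_f)/\mathsf A(\mathcal K_g)=\mathsf A(\mathcal Q)=\mathsf A(\mathcal Q^+)=\mathsf A(\mathcal K_{f^+})/\mathsf A(\mathcal K_{g^+}).$$
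Grade by an ample class on $Y'$ and take plethystic logarithms. Theorem C then handles the remaining classes. ∎

We will cross the wall for two kinds of sheaves. Let $\mathcal C$ be either $\mathcal C_\mu$, or the class $\mathcal C_L$ of sheaves $L\otimes I_Z$, where $L$ is a fixed line bundle and $g(Z)$ is finite.

**Lemma 6.** *The sheaves $E\in\mathcal C$ with fixed $\mathrm{ch}_1$ and $\chi(E)\ge-N$ form a bounded family.*

*Proof.* Let $L'$ be a line bundle. We claim that those sheaves $f_*(E\otimes L')$ whose Euler characteristic exceeds a given number form a bounded family.

For $\mathcal C_L$, they are subsheaves of bounded colength in a fixed sheaf. For $\mathcal C_\mu$, the sheaf $f_*E$ is pure and semistable, by adjunction. Choose a map $L'\to f^*\mathcal O(k\omega)^{\oplus j}$ that is a subbundle off the exceptional locus. It embeds $f_*(E\otimes L')$ in $f_*E(k\omega)^{\oplus j}$. So these sheaves are pure, their maximal slopes are bounded, and their two leading Hilbert coefficients are fixed. The claim follows from [L, Theorem 4.4].

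In particular, $\chi(E\otimes L')\le\chi(f_*(E\otimes L'))$ is bounded above for every $L'$. Since $\chi(E)\ge-N$, Riemann–Roch applied to $L'^{\pm1}$ leaves finitely many possibilities for $\mathrm{ch}(E)$.

The image $E'$ of $f^*f_*E\to E$ is the quotient of $f^*f_*E$ by its maximal subsheaf of dimension at most one. So the sheaves $E'$ are bounded. We have $f_*E'=f_*E$ and $R^1f_*E'=0$, so $H^0(E/E')=0$. The sheaves $E/E'$ have dimension at most one, no sections, and finitely many Hilbert polynomials. They are therefore bounded too. ∎

### Wall-crossing

The following is a version of Toda's Hall algebra argument that uses only sheaves.

Let $\mathrm{Coh}_0$ consist of the sheaves whose support has finite image in $Y'$. The Serre quotient $\mathrm{Coh}/\mathrm{Coh}_0$ is the same for $X$ and $X^+$. The class $\mathcal C$ consists of the sheaves that have no nonzero subsheaf in $\mathrm{Coh}_0$ and whose image lies in a class $\bar{\mathcal C}$ of this quotient. Here $\bar{\mathcal C}$ is either the semistable objects of slope $\mu$, or the single object $L$. The same $\bar{\mathcal C}$ defines the corresponding class $\mathcal C^+$ on $X^+$.

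Let $\mathcal E$ consist of the sheaves with image in $\bar{\mathcal C}$ whose maximal $\mathrm{Coh}_0$-subsheaf lies in $\mathcal F$. Put $\mathcal P=\mathcal E\cap{}^\perp\mathcal F$. That maximal subsheaf, and the torsion pair $({}^\perp\mathcal F,\mathcal F)$, give two factorizations:
$$\mathsf A(\mathcal F)\,\mathsf A(\mathcal C)=\mathsf A(\mathcal E)=\mathsf A(\mathcal P)\,\mathsf A(\mathcal F).\tag{10}$$
Each coefficient is a finite sum. This follows from Lemma 6, because objects of $\mathcal F$ have effective class and $\chi\le0$. The same identity holds on $X^+$.

An object of the heart lies in $\mathcal P$ exactly when its image is in $\bar{\mathcal C}$ and it has no nonzero subobject supported over a finite subset of $Y'$. Hence $\Phi(\mathcal P)=\mathcal P^+$.

From now on, $\beta$ runs over the effective classes contracted by $g$. Harder–Narasimhan filtrations and Theorem C give
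$$\mathsf A(\mathcal F)=\operatorname{Exp}\Big(\sum_{\beta,\ n\ge1}\frac{\Omega_\beta}{y^{-1}-y}\,x^{(\beta,-n)}\Big).$$
By Lemma 5, $\mathsf A(\mathcal F^+)$ is given by the same formula with $x^{(-\beta,-n)}$ and $n\ge0$.

Fix $v$ and write $k(\gamma)=\chi(\gamma,v)$. Conjugation by $\mathsf A(\mathcal F)$ multiplies $x^v$, in commuting variables, by the ratio of the two series obtained from $\mathsf A(\mathcal F)$ by the substitutions $x^\gamma\mapsto(-y)^{\pm k(\gamma)}x^\gamma$. Since $x^{(\beta,-n)}=q^nt^{-\beta}$, this ratio is
$$\prod_{\beta}\prod_{n\ge1}G_{\beta,\;c_1(v)\cdot\beta+n\operatorname{rk}v}(q^nt^{-\beta}).\tag{11}$$

Take $\mathcal C=\mathcal C_\mu$, and write $m=P\cdot\beta$. Logarithms commute with conjugation, so (10), (11) and $\Phi(\mathcal P)=\mathcal P^+$ give
$$q^{-\psi_0(P)}t^{-\psi_1(P)}\,\mathsf Z_X(P)\prod_{\beta,\,n\ge1}G_{\beta,m}(q^nt^{-\beta})=\mathsf Z_{X^+}(P)\prod_{\beta,\,n\ge0}G_{\beta,-m}(q^nt^\beta).\tag{12}$$

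### The monomial factor

Toda finds $\psi_0$ and $\psi_1$ for an irreducible curve by deformation. We obtain them in general from rank one sheaves.

Take $\mathcal C=\mathcal C_L$, write $m=L\cdot\beta$, and let $L^+$ be the strict transform of $L$. Multiply (10) by $y^{-1}-y$ after solving for $\mathsf A(\mathcal P)$, and set $u_1=u_2=1$. Let $I$ be the Behrend-weighted series of the ideals $I_Z$ with $g(Z)$ finite, counted with $q^{\chi(\mathcal O_Z)}t^{[Z]}$. Define $I^+$ on $X^+$ in the same way. Let the subscript $L$ denote the substitution $t^\beta\mapsto q^{L\cdot\beta}t^\beta$. Then
$$x^{\Phi_*v(L)}I_L\prod_{\beta,\,n\ge1}G_{\beta,n+m}(q^nt^{-\beta})=x^{v(L^+)}I^+_L\prod_{\beta,\,n\ge0}G_{\beta,n-m}(q^nt^\beta).\tag{13}$$

For $L=\mathcal O$ the monomials cancel, and (13) is a case of the curve counting flop formula of Toda and Calabrese. The series $I$ involves only nonnegative multiples of the contracted ray, and $I^+$ only nonpositive ones. Hence there is an invertible series $J(q)$ with
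$$I=J(q)\prod_{\beta,\,n\ge1}G_{\beta,n}(q^nt^\beta),\qquad I^+=J(q)\prod_{\beta,\,n\ge1}G_{\beta,n}(q^nt^{-\beta}).$$

Substitute these into (13) with $L$ ample. All but finitely many factors cancel, and (2) gives
$$x^{\Phi_*v(L)-v(L^+)}=\prod_\beta\prod_{n=0}^{m-1}\frac{G_{\beta,m-n}(q^{-n}t^{-\beta})}{G_{\beta,m-n}(q^nt^\beta)}=\prod_\beta\prod_{n=0}^{m-1}(q^{-n}t^{-\beta})^{(m-n)n_\beta}.$$
Therefore
$$\Phi_*v(L)-v(L^+)=\sum_\beta n_\beta\Big(0,\,0,\,\frac{m^2+m}2\,\beta,\,\frac{m^3-m}6\Big).$$
Replace $L$ by $L^{j}$ and compare the terms linear in $j$. On the left, this term is $(0,0,\psi_1(L),2\psi_0(L))$. Since ample classes span $H^2$, we get
$$\psi_1(P)=\frac12\sum_\beta n_\beta(P\cdot\beta)\,\beta,\qquad\psi_0(P)=-\frac1{12}\sum_\beta n_\beta\,P\cdot\beta.$$

By (2) and (3), equation (12) now reads
$$\mathsf Z_{X^+}(P)=\mathsf Z_X(P)\prod_\beta\Theta_{\beta,P\cdot\beta}.$$

Finally, multiply these formulas along the chain from $X$ to $X^\dagger$. By Lemma 5, the polynomials $\Omega_\beta$ are the same at every step. By (2) and (3), $\Theta_{-\beta,-m}=\Theta_{\beta,m}^{-1}$, so a class that is flopped and then flopped back contributes nothing. The factors that remain are those for which $\beta$ is effective on $X$ and $-\beta$ is effective on $X^\dagger$. This proves Theorem A. ∎

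## References

[A] N. A'Campo, *Le nombre de Lefschetz d'une monodromie*, Indag. Math. 35 (1973).

[BBBBJ] O. Ben-Bassat, C. Brav, V. Bussi, D. Joyce, *A 'Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications*, Geom. Topol. 19 (2015).

[BD] C. Brav, T. Dyckerhoff, *Relative Calabi–Yau structures II*, Selecta Math. 27 (2021).

[Br] T. Bridgeland, *Flops and derived categories*, Invent. Math. 147 (2002).

[Da] B. Davison, *Refined invariants of flopping curves and finite-dimensional Jacobi algebras*, arXiv:1903.00659.

[De] P. Descombes, *Hyperbolic localization in Donaldson–Thomas theory*, arXiv:2506.22400.

[DHKSV] B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann, E. Vasserot, *Hecke operators on symplectic surfaces and χ-independence*, arXiv:2607.01355.

[DM1] B. Davison, S. Meinhardt, *The motivic Donaldson–Thomas invariants of (−2)-curves*, arXiv:1208.2462.

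[DM2] B. Davison, S. Meinhardt, *Cohomological Donaldson–Thomas theory of a quiver with potential and quantum enveloping algebras*, Invent. Math. 221 (2020).

[HK] Z. Hua, B. Keller, *Quivers with analytic potentials*, arXiv:1909.13517.

[J1] D. Joyce, *Configurations in abelian categories III*, Adv. Math. 215 (2007).

[J2] D. Joyce, *A classical model for derived critical loci*, J. Differential Geom. 101 (2015).

[JU] D. Joyce, M. Upmeier, *Orientation data for moduli spaces of coherent sheaves over Calabi–Yau 3-folds*, arXiv:2001.00113.

[Ka] S. Katz, *Genus zero Gopakumar–Vafa invariants of contractible curves*, J. Differential Geom. 79 (2008).

[Ko] J. Kollár, *Flops*, Nagoya Math. J. 113 (1989).

[KS] M. Kontsevich, Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, Commun. Number Theory Phys. 5 (2011).

[L] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004).

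[R] M. Reid, *Minimal models of canonical 3-folds*, Adv. Stud. Pure Math. 1 (1983).

[T] Y. Toda, *Flops and the S-duality conjecture*, arXiv:1311.7476.

[T2] Y. Toda, *Birational geometry for d-critical loci and wall-crossing in Calabi–Yau 3-folds*, arXiv:1805.00182.

[V1] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).

[V2] M. Van den Bergh, *Calabi–Yau algebras and superpotentials*, Selecta Math. 21 (2015).

[vG1] O. van Garderen, *Donaldson–Thomas invariants of length 2 flops*, arXiv:2008.02591.

[vG2] O. van Garderen, *Vanishing and symmetries of BPS invariants for cDV singularities*, arXiv:2207.13540.
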